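\documentclass[12pt, letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmN}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Int}{\mathbb Z}
\newcommand{\Comp}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathrm C}
\newcommand{\M}{\mathcal M_1}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\GL}{\overline{\mathrm{GL}(A)}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Stable rank of simple C*-algebras generated by solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
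A simple C*-algebra which is generated by a virtually solvable group of unitaries is shown to have stable rank one. Thus, if $G$ is a virtually solvable discrete group, then the invertible elements are dense in every simple quotient of $\mathrm C^*(G)$, and in every simple twisted group C*-algebra of $G$. No assumption is made on the Hirsch length, on the traces, or on the existence of a Cartan subalgebra, and the algebras need not absorb the Jiang--Su algebra.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A unital C*-algebra $A$ has stable rank one, written $\mathrm{tsr}(A)=1$, if its group $\mathrm{GL}(A)$ of invertible elements is dense \cite{Rieffel}. Among simple, finite, nuclear C*-algebras this is a true restriction, since Villadsen \cite{Vill} constructed simple AH algebras of every stable rank. It does hold for the simple finite unital algebras which absorb the Jiang--Su algebra $\ZZ$ \cite{Ror-Z}.

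The C*-algebra of a nontrivial discrete amenable group is never simple, but it has many simple quotients, all of them finite and nuclear. How regular are they? Winter asks when they are classifiable \cite[Question 6.9]{Winter-QDQ}. They have finite nuclear dimension if the group is finitely generated and nilpotent (Eckhardt and McKenney \cite{EM}), and, more generally, if it is virtually polycyclic (Eckhardt and Wu \cite{EW}). In these cases the infinite dimensional simple quotients are $\ZZ$-stable \cite{Winter-Z}, and hence have stable rank one. Sufficient conditions for a twisted group C*-algebra to have stable rank one, of a quite different kind, were given by B\'edos and Omland \cite{BO}.

For general solvable groups this route is closed. A crossed product $\C(X)\rtimes\Int$ is generated by the metabelian group $\C(X,\mathbb T)\rtimes \Int$, and Giol and Kerr \cite{GK} found simple ones which are not $\ZZ$-stable. On the other hand, these examples do have stable rank one. This was proved for minimal homeomorphisms by Alboiu and Lutley \cite{AL}, and by Li and Niu \cite{LN} for free minimal $\Int^d$-actions, and for free minimal actions of amenable groups which have the uniform Rokhlin property and Cuntz comparison of open sets. On finite dimensional spaces, free minimal actions of infinite amenable groups even have $\ZZ$-stable crossed products, by Kerr and Naryshkin \cite{KN} in the elementary amenable case and by Glasner and Liu \cite{GL} in general.

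One is thus led to ask whether stable rank one is the regularity property which survives for all simple quotients of solvable groups. To our knowledge this was not known even for metabelian groups. We show that the answer is yes.

\begin{thmN}[Theorem \ref{main}]
Let $A$ be a simple unital C*-algebra which is generated by a virtually solvable subgroup of its unitary group. Then $\mathrm{tsr}(A)=1$.
\end{thmN}

Let $G$ be a virtually solvable discrete group. The theorem has the following consequences:
\begin{itemize}
\item Every simple quotient of $\C^*(G)$, or of a twisted group C*-algebra $\C^*(G,\sigma)$, has stable rank one (Corollary \ref{cor-group}).
\item The same holds for amenable linear groups which are finitely generated or defined in characteristic zero (Corollary \ref{cor-linear}).
\item Every simple quotient of a twisted crossed product $\C(X)\rtimes_\sigma G$ has stable rank one, whatever the compact space $X$ and the isotropy of the action (Corollary \ref{cor-crossed}).
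\item All these algebras have cancellation of projections, weak cancellation in the Cuntz semigroup, and real rank at most one (Corollary \ref{cor-canc}).
\end{itemize}

As in \cite{Ror-UHF} and \cite{LN}, the proof approximates zero divisors. From \cite{LN} we take the plan of moving the zeros of such an element to an open set, and letting this set absorb the boundary of a block decomposition. In the present setting, however, there is no free action, no Rokhlin tower and no conditional expectation, and a commutative subalgebra has first to be found. In Section \ref{sec-support} we use the derived series to show that either $A$ is $\ZZ$-stable, or it has an invariant subalgebra $\C(X)$ such that every nonzero positive element of $A$ dominates a nonzero function. This subalgebra may be far from maximal abelian, and the action on $X$ may be far from free. Sections \ref{sec-part} and \ref{sec-comp} supply the block decompositions and the comparison theorem which such actions require. Section \ref{sec-zero} contains the factorization which turns them into invertible approximants.

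The theorem does not decide which of these algebras are classifiable, and we leave open the case of general amenable groups (see Section \ref{sec-remark}).

\section{Notation and preliminaries}

\subsection{Actions of amenable groups}
For a countable amenable group $\Gamma$ acting on a compact metrizable space $X$, let $\M(X,\Gamma)$ denote the compact set of invariant Borel probability measures. We use two standard facts without further comment. Suppose that $f$ is upper semicontinuous and that $\int f\,d\mu<\delta$ for all $\mu\in\M(X,\Gamma)$.
\begin{enumerate}
\item If the finite set $\Phi\subseteq\Gamma$ is sufficiently left invariant, then $\abs\Phi^{-1}\sum_{g\in\Phi}f(gx)<\delta$ for all $x\in X$.
\item If $f$ is the limit of a decreasing sequence of upper semicontinuous functions $f_n$, then, for large $n$, one has $\int f_n\,d\mu<\delta$ for all $\mu\in\M(X,\Gamma)$.
\end{enumerate}
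In particular, if all orbits are infinite, then every point has closed neighbourhoods of uniformly small measure. If the action is minimal and $X$ is infinite, then every orbit meets every nonempty open set in infinitely many points.

Recall that $\Gamma$ has symmetric F{\o}lner sets. Also, by \cite[Theorem 4.3]{DHZ}, $\Gamma$ can be partitioned into right translates of finitely many finite sets, called shapes, which are as left invariant as one wishes.

\begin{lem}\label{finite-orbits}
Let $\Gamma$ act minimally on $X$, and let $N$ be a normal subgroup which has a finite orbit. Then all $N$-orbits have the same cardinality, and the $N$-invariant continuous functions separate the $N$-orbits.
\end{lem}

\begin{proof}
Let $r$ be the least cardinality of an $N$-orbit. The set $\{x:\abs{Nx}\le r\}$ is closed and $\Gamma$-invariant, so it is $X$. If $n_1x,\dots,n_rx$ are distinct, then $n_1y,\dots,n_ry$ are distinct for $y$ near $x$, and so they exhaust $Ny$. Hence $x\mapsto\sum_{y\in Nx}f(y)$ is continuous for every $f\in\C(X)$, and these functions separate the orbits.
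\end{proof}

\subsection{Cuntz comparison and $\ZZ$-stability}
We write $a\precsim b$ for Cuntz subequivalence of positive elements of matrix algebras over $A$, and $[a]$ for the class of $a$. Let $f_\eps$ be the function which is $0$ on $[0,\eps/2]$, is $1$ on $[\eps,\infty)$, and is linear in between. The following facts are from \cite[Section 2]{Ror-UHF2}.
\begin{itemize}
\item If $a\precsim b$ and $\eps>0$, there is $r$ with $r^*r=f_\eps(a)$ and $rr^*\in\overline{bAb}$.
\item If $\norm{a-b}<\eps$, then $(a-\eps)_+=d^*bd$ for some $d$.
\end{itemize}

\begin{defn}[cf.~\cite{KM}]
A subalgebra $B\subseteq A$ \emph{supports} $A$ if, for every nonzero $q\in A^+$, there is a nonzero $b\in B^+$ with $b\precsim q$.
\end{defn}

Suppose that $\C(X)\subseteq A$ is normalized by a unitary group $\Gamma$, so that $\gamma f\gamma^*=f\circ\gamma^{-1}$. For an open set $U\subseteq X$, let $[U]$ be the class in $A$ of any positive function whose nonzero set is $U$. Then $[\gamma U]=[U]$ and $[U\cup V]\le[U]+[V]$, with equality if $U$ and $V$ are disjoint. If the action is minimal and $X$ is infinite, then for each $n$ and each nonempty open $U$, every point has a neighbourhood $W$ with $n[W]\le[U]$.

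$\ZZ$-stability passes to matrix algebras, direct sums and quotients \cite{TW}. We also need the following.

\begin{thm}\label{Z-facts}
Let $T$ be a unital separable C*-algebra.
\begin{enumerate}
\item If a unital separable subhomogeneous C*-algebra without characters maps unitally into the central sequence algebra of $T$, then $T$ is $\ZZ$-stable \textup{(\cite{DT}; see also \cite{KR})}.
\item Let $T$ be $\ZZ$-stable and let $J\ge1$. Then $(J+2)[a]\le(J+1)[b]$ implies $[a]\le[b]$, and for every $q\in T^+$ there is $b\in T^+$ with $J[b]\le[q]\le(J+1)[b]$. If $T$ is also simple and finite, then $\mathrm{tsr}(T)=1$ \textup{(\cite[Sections 4 and 6]{Ror-Z})}.
\item If $T$ is simple, nuclear and $\ZZ$-stable, and has a unique tracial state, then every crossed product of $T$ by a countable amenable group is $\ZZ$-stable \textup{(\cite{Sato})}.
\end{enumerate}
\end{thm}

\subsection{Invariant subalgebras}
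Let $A$ be a simple unital C*-algebra generated by an amenable group $\Gamma$ of unitaries. The span of $\Gamma$ is dense in $A$. A state fixed by conjugation by $\Gamma$ is a trace, so $A$ is finite. A subalgebra is called \emph{invariant} if it is normalized by $\Gamma$.

\begin{lem}\label{invariant}
\begin{enumerate}
\item For every nonzero $q\in A^+$ there are $g_1,\dots,g_J\in\Gamma$ such that $\sum_jg_j^*qg_j$ is invertible.
\item Let $B$ be an invariant unital subalgebra. Then $\Gamma$ acts minimally on the spectrum of the centre $\mathrm Z(B)$. If $B$ has a nonzero finite dimensional representation, then $B$ is homogeneous.
\end{enumerate}
\end{lem}

\begin{proof}
If a state vanishes on every $g^*qg$, then $q$ is zero in its GNS representation, which contradicts simplicity. Now (1) follows from compactness of the state space.

By (1), neither $B$ nor $\mathrm Z(B)$ has a nontrivial invariant ideal. Let $s$ be the least dimension of an irreducible representation of $B$. If $s$ is finite, the common kernel of the $s$-dimensional irreducible representations is invariant, and hence zero. So every irreducible representation has dimension $s$.
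\end{proof}

If $\C(X)\subseteq\mathrm Z(B)$ and $x\in X$, write $B_x=B/\C_0(X\setminus\{x\})B$ for the fibre, and $b_x$ for the image of $b$. The function $x\mapsto\norm{b_x}$ is upper semicontinuous. If $B$ is unital and homogeneous, then its fibres over its centre are matrix algebras.

\section{Some lemmas on partitions}\label{sec-part}

In this section $\Gamma$ is a countable amenable group acting on a compact metrizable space $X$. The action need not be free.

\begin{lem}\label{pieces}
Let the action be minimal, and let $W\subseteq X$ be open and nonempty. There are disjoint open sets $P_1,\dots,P_n$, each contained in a translate of $W$, and an open set $Z\supseteq X\setminus\bigcup_jP_j$ which is a finite union of translates of mutually disjoint open subsets of $W$.
\end{lem}

\begin{proof}
Choose a continuous $\varphi:X\to[0,1]$ which vanishes off $W$ and attains the value $1$. Choose $g_1,\dots,g_n$ such that the sets $g_j\{\varphi>1/2\}$ cover $X$. Take disjoint open intervals $I_j\subseteq(0,1/2)$ and points $c_j\in I_j$, and put
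$$P_j=g_j\{\varphi>c_j\}\setminus\bigcup_{i<j}g_i\{\varphi\ge c_i\},\qquad Z=\bigcup_jg_j\{\varphi\in I_j\}.$$
Let $x$ lie in no $P_j$, and let $j$ be least with $\varphi(g_j^{-1}x)\ge c_j$. Then equality holds, so $x\in Z$.
\end{proof}

The next lemma distributes small pieces evenly among a prescribed number of classes, for all invariant measures at once. Each piece is given, locally, to the class which has received the least so far.

\begin{lem}\label{balance}
For $J\ge1$ and $\eps>0$ there is $\eta>0$ with the following property. Let $P_1,\dots,P_n$ be disjoint open sets with $\nu(\overline{P_j})<\eta$ for all $j$ and all $\nu\in\M(X,\Gamma)$. Let $p:X\to[0,1]$ be continuous and vanish off $P=\bigcup_jP_j$. Then there are disjoint open sets $Q_1,\dots,Q_J\subseteq P$ such that, for all $i$ and all $\nu\in\M(X,\Gamma)$,
$$\nu\Big(P\setminus\bigcup_aQ_a\Big)<\eps\qquad\text{and}\qquad\abs{\int_{Q_i}p\,d\nu-\frac1J\int p\,d\nu}<\eps .$$
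\end{lem}

\begin{proof}
Choose $t\in(0,1)$ with $\sqrt{5t}<\eps/2$, and $\eta\in(0,t)$ with $J(2/t+1)\eta<\eps/2$. The functions $p_j=p1_{P_j}$ are continuous. Choose $\rho>0$ with $3\rho n<t$, and a finite set $\Psi_0\subseteq\Gamma$ such that
\begin{equation}\label{sparse}
\abs{\{g\in\Psi_0:gx\in P_j\}}\le\eta\abs{\Psi_0},\qquad x\in X,\ 1\le j\le n.
\end{equation}
Let $Sf(x)=\abs\Psi^{-1}\sum_{g\in\Psi}f(gx)$, where $\Psi$ is a symmetric F{\o}lner set so invariant that $Sp_j\le\eta$ for all $j$ and
\begin{equation}\label{slow}
\abs{Sf(gx)-Sf(x)}\le\rho/2,\qquad g\in\Psi_0,\ x\in X,\ 0\le f\le1.
\end{equation}
Note that $S$ is self-adjoint on each $L^2(\nu)$.

Take a continuous partition of unity $(\chi_r)_{r\in\Int}$ on $\mathbb R$ such that $\chi_r$ is supported in $[rt,(r+1)t+\rho]$ and equals $1$ on $[rt+\rho,(r+1)t]$. For $j=1,\dots,n$ in turn, and $i=1,\dots,J$, define the continuous functions
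$$L_{i,j}=S^2\Big(\sum_{k<j}\lambda_{i,k}p_k\Big),\qquad\lambda_{i,j}=\sum_{r}\prod_{a=1}^J\chi_{r_a}(L_{a,j}+3\rho j),$$
where the last sum is over those $r\in\Int^J$ whose first minimal coordinate is the $i$th. Then $\sum_i\lambda_{i,j}=1$. Wherever $\lambda_{i,j}>0$ one has $L_{i,j}\le L_{a,j}+2t$ for all $a$, and hence $L_{i,j}\le J^{-1}S^2(\sum_{k<j}p_k)+2t$.

Put $c_i=\sum_j\lambda_{i,j}p_j$, so that $\sum_ic_i=p$. In $L^2(\nu)$,
\begin{align*}
\sum_i\norm{Sc_i}^2&=2\sum_{i,j}\int\lambda_{i,j}p_jL_{i,j}\,d\nu+\sum_{i,j}\int\lambda_{i,j}p_j\,S^2(\lambda_{i,j}p_j)\,d\nu\\
&\le\frac2J\sum_{k<j}\int p_j\,S^2p_k\,d\nu+4t+\eta\ \le\ \frac1J\norm{Sp}^2+5t.
\end{align*}
Thus $\sum_i\norm{S(c_i-p/J)}^2\le5t$. Since $S$ preserves integrals,
\begin{equation}\label{even}
\abs{\int(c_i-p/J)\,d\nu}<\eps/2 .
\end{equation}

Let $R_{a,r}$ be the set of points $y$ such that, for some $j$, one has $y\in P_j$ and $L_{a,j}(y)+3\rho j\in(rt,rt+\rho)$. For each $a$, this set is nonempty for at most $2/t+1$ values of $r$. If $y,y'\in\Psi_0x$ and $j<j'$, then, by \eqref{slow},
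$$L_{a,j'}(y')+3\rho j'\ge L_{a,j}(y')+3\rho j+3\rho\ge L_{a,j}(y)+3\rho j+2\rho.$$
So $R_{a,r}\cap\Psi_0x$ lies in a single $P_j$. Integrating \eqref{sparse} gives $\nu(R_{a,r})\le\eta$, and therefore $R=\bigcup_{a,r}R_{a,r}$ satisfies $\nu(R)<\eps/2$.

On $P_j\setminus R$ each $\lambda_{i,j}$ takes only the values $0$ and $1$. Put $Q_i=\bigcup_j\{y\in P_j:\lambda_{i,j}(y)>1/2\}$. These sets are open and disjoint, they cover $P\setminus R$, and $c_i=p1_{Q_i}$ off $R$. The lemma now follows from \eqref{even}.
\end{proof}

Next we smooth a colouring by a local rule. Let $\Omega_m=\{1,\dots,m\}^\Gamma$, with the action $(sc)(g)=c(gs)$. Fix a finite set $F\subseteq\Gamma$. A \emph{labelling} is a continuous map $\ell:\Omega_m\to\{1,\dots,m\}$, and its \emph{cut} is the function
$$b_\ell(c)=\abs{\{s\in F:\ell(sc)\ne\ell(c)\}}.$$

\begin{lem}\label{fusion}
For labellings $\ell,\ell'$ and $\eta>0$, there is a labelling $\ell''$ with $\ell''(c)\in\{\ell(c),\ell'(c)\}$ for all $c$, such that
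$$\int b_{\ell''}\,d\mu\le\min\Big\{\int b_\ell\,d\mu,\ \int b_{\ell'}\,d\mu+\eta\Big\},\qquad\mu\in\M(\Omega_m,\Gamma).$$
\end{lem}

\begin{proof}
Let $w=b_{\ell'}-b_\ell$. For $c\in\Omega_m$ and a finite set $T\subseteq\Gamma$, put
$$\partial(T)=\sum_{g\in\Gamma}\sum_{s\in F}\abs{1_T(sg)-1_T(g)},\qquad e_c(T)=\partial(T)+\sum_{g\in T}w(gc).$$
Then $e_c(\emptyset)=0$, $e_{gc}(T)=e_c(Tg)$, and $e_c$ is submodular:
$$e_c(T\cup T')+e_c(T\cap T')\le e_c(T)+e_c(T').$$
Fix a tiling of $\Gamma$ all of whose shapes $S$ satisfy $\partial(S)\le\eta\abs S$. Call $T$ \emph{$c$-good} if it lies in some right translate of a shape and $e_c(T)\le e_c(T')$ for all $T'\subseteq T$. By submodularity,
\begin{equation}\label{good}
e_c(T'\cup T)\le e_c(T')\qquad\text{for every finite $T'$ and every $c$-good $T$.}
\end{equation}
Let $O$ be the set of $c$ such that the identity of $\Gamma$ lies in a $c$-good set. Then $O$ is clopen, and $gc\in O$ exactly when $g$ lies in a $c$-good set. Let $\ell''$ be $\ell'$ on $O$ and $\ell$ elsewhere. Then $b_{\ell''}\le b_\ell+H$, where
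$$H(c)=w(c)1_O(c)+\sum_{s\in F}\abs{1_O(sc)-1_O(c)}.$$

Let $E$ be a finite union of tiles, and let $T_E$ be the union of the $c$-good subsets of $E$. In the $k$th tile of $E$ choose a subset $T_k$ which minimizes $e_c$. It is $c$-good, and it does at least as well as the empty set and the whole tile. By \eqref{good} and submodularity,
$$e_c(T_E)\le e_c\Big(\bigcup_kT_k\Big)\le\sum_ke_c(T_k)\le\min\Big\{0,\ \sum_{g\in E}w(gc)+\eta\abs E\Big\}.$$
Now let $E$ run through a left F{\o}lner sequence of unions of tiles. Away from a bounded neighbourhood of the boundary of $E$, one has $g\in T_E$ if and only if $gc\in O$. Hence $e_c(T_E)=\sum_{g\in E}H(gc)+o(\abs E)$, uniformly in $c$. Integrating and dividing by $\abs E$ gives $\int H\,d\mu\le\min\{0,\int w\,d\mu+\eta\}$, as required.
\end{proof}

\begin{lem}\label{labelling}
For each $\delta>0$ there is a finite set $\Phi\subseteq\Gamma$ such that, for every $m$, there is a labelling $\ell$ of $\Omega_m$ with $\ell(c)\in c(\Phi)$ for all $c$, and $\int b_\ell\,d\mu<\delta$ for all $\mu\in\M(\Omega_m,\Gamma)$.
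\end{lem}

\begin{proof}
We use min-wise hashing \cite{Broder}. Choose $\Phi$ with $\sum_{s\in F}\abs{\Phi\triangle\Phi s}<\delta\abs\Phi/2$. Put
$$I(c)=\{(i,k):1\le k\le\abs{\Phi\cap c^{-1}(i)}\}\subseteq\{1,\dots,m\}\times\{1,\dots,\abs\Phi\}.$$
Then $\abs{I(c)}=\abs\Phi$ and $\abs{I(c)\triangle I(sc)}\le\abs{\Phi\triangle\Phi s}$. For a linear order $\omega$ on $\{1,\dots,m\}\times\{1,\dots,\abs\Phi\}$, let $\ell_\omega(c)$ be the first coordinate of the $\omega$-least element of $I(c)$. The least elements of $I(c)$ and $I(sc)$ differ for a proportion at most $\abs{\Phi\triangle\Phi s}/\abs\Phi$ of the orders. So for each $\mu$ there is an $\omega$ with $\int b_{\ell_\omega}\,d\mu<\delta/2$. Combine the finitely many $\ell_\omega$, one after another, by Lemma \ref{fusion} with $\eta=\delta/2$.
\end{proof}

\begin{prop}\label{blocks}
Let the action be minimal and let $X$ be infinite. For every finite $F\subseteq\Gamma$ and every $\delta>0$, there are continuous functions $\theta_1,\dots,\theta_m:X\to[0,1]$ with disjoint supports such that, with $\theta=\sum_j\theta_j$,
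\begin{enumerate}
\item $\supp\theta_j\cap s\supp\theta_k=\emptyset$ for $s\in F$ and $j\ne k$, and
\item $\mu(\supp\theta_j)<\delta$ and $\mu(\supp(1-\theta))<\delta$ for all $j$ and all $\mu\in\M(X,\Gamma)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\Phi$ from Lemma \ref{labelling} for $\delta/2$. Choose $m$ with $2\abs\Phi/m<\delta$, and let $\ell$ be the corresponding labelling. Let $\Phi'\supseteq\Phi$ be a finite set of coordinates which determines $\ell(c)$ and all the $\ell(sc)$, $s\in F$. Fix $\eps<\min\{1/2m,\delta/4\abs{\Phi'}\}$, and take $\eta\le\eps$ from Lemma \ref{balance} for $J=m$ and $\eps$.

Apply Lemma \ref{pieces} to a set $W$ whose closure has measure less than $\eta$ for all $\mu$. Then $\mu(Z)<\eps$. Apply Lemma \ref{balance} to a function $p$ which vanishes off $\bigcup_jP_j$ and equals $1$ off $Z$. This gives disjoint open sets $Q_1,\dots,Q_m$ with
$$\mu(Q_i)<\frac1m+2\eps<\frac2m\qquad\text{and}\qquad\mu\Big(X\setminus\bigcup_iQ_i\Big)<2\eps.$$

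Define an equivariant Borel map $x\mapsto c_x\in\Omega_m$ by $c_x(g)=i$ if $gx\in Q_i$, and $c_x(g)=1$ if $gx$ lies in no $Q_i$. On the open set $X_0=\{x:\Phi'x\subseteq\bigcup_iQ_i\}$, the restriction $c_x|_{\Phi'}$ is locally constant. Therefore the sets
$$O_j=\{x\in X_0:\ell(c_x)=j\text{ and }\ell(c_{sx})=j\text{ for all }s\in F\}$$
are open. They are disjoint, and $O_j\cap sO_k=\emptyset$ for $s\in F$ and $j\ne k$. Since $O_j\subseteq\Phi^{-1}Q_j$, one has $\mu(O_j)<\delta$. Also, the complement of $\bigcup_jO_j$ has measure less than $2\eps\abs{\Phi'}+\delta/2<\delta$. Choose $\theta_j$ compactly supported in $O_j$ and equal to $1$ on a sufficiently large open subset.
\end{proof}

\section{Comparison of small sets}\label{sec-comp}

In this section $\C(X)\subseteq A$ is a separable unital subalgebra, normalized by a countable amenable group $\Gamma$ of unitaries. We begin with abelian actions. The proof is a continuous form of the greedy matching arguments of \cite{DZ} and \cite{Nar-poly}.

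\begin{lem}\label{abelian}
Let $\Lambda\le\Gamma$ act on $X$ through an abelian group. Let $K_1,\dots,K_r$ be closed and $U_1,\dots,U_r$ be open, with
$$2\sum_i\nu(K_i)<\sum_i\nu(U_i),\qquad\nu\in\M(X,\Lambda).$$
Then there are open sets $V_i\supseteq K_i$ with $\sum_i[V_i]\le2\sum_i[U_i]$.
\end{lem}

\begin{proof}
Let $X'=X\times\Int/r$, with the product action of $\Lambda\times\Int/r$. Put $K=\bigcup_iK_i\times\{i\}$ and $U=\bigcup_iU_i\times\{i\}$. Define the class of an open subset of $X'$ to be the sum of the classes of its $r$ sheets.

Choose continuous functions $k:X'\to[0,2]$ and $u:X'\to[0,1]$ such that $k=2$ on $K$, $u=0$ off $U$, and $\int k\,d\nu<\int u\,d\nu$ for all invariant $\nu$. By compactness, this inequality already holds for all measures invariant under some finitely generated subgroup. Regard that subgroup as an action of $\Int^d$ on $X'$. From now on, $\nu$ ranges over $\M(X',\Int^d)$.

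Given a sequence $g_1,g_2,\dots$ in $\Int^d$, put $k_0=k$, $u_0=u$, and
$$m_j=\min\{k_{j-1},u_{j-1}\circ g_j\},\qquad k_j=k_{j-1}-m_j,\qquad u_j=u_{j-1}-m_j\circ g_j^{-1}.$$
Then $k_n\cdot(u_n\circ g_j)=0$ for $j\le n$. Consider the open sets $O_j=\{k_j>0\}\cap\{u_{j-1}\circ g_j>0\}$. On $g_jO_j$ one has $u_{j-1}>0$ and $u_j=0$, so the sets $g_jO_j$ are disjoint subsets of $U$. Moreover, since $u\le1$,
\begin{equation}\label{stuck}
k(x)=2\ \text{ and }\ x\notin O_1\cup\dots\cup O_n\quad\Longrightarrow\quad k_n(x)=2.
\end{equation}

First let $(g_j)$ enumerate $\Int^d$, and let $k_\infty$ and $u_\infty$ be the decreasing limits. If $\nu$ is ergodic and $\int k_\infty\,d\nu>0$, then $u_\infty=0$ almost everywhere. This is impossible, since $\int(u_\infty-k_\infty)\,d\nu=\int(u-k)\,d\nu>0$. So $\int k_\infty\,d\nu=0$ for all $\nu$, and we may fix $n$ with
\begin{equation}\label{tiny}
2^d\sup_\nu\int k_n\,d\nu<\inf_\nu\int u\,d\nu.
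\end{equation}

Now run the procedure again, starting from the pair $(k_n,u)$, along an enumeration of a box $B=[-R,R]^d\cap\Int^d$. Call the resulting open sets $O_j'$. Suppose that the final value of the first function is positive at $x$. Then the second function has been reduced to zero on $Bx$. All of the mass removed there came from $(B-B)x$, so
$$\sum_{g\in B}u(gx)\le\sum_{g\in B-B}k_n(gx).$$
Since $\abs{B-B}\le2^d\abs B$, this contradicts \eqref{tiny} once $R$ is large, uniformly in $x$. So the first function ends at zero. By \eqref{stuck}, applied to both runs, the $O_j$ with $j\le n$ and the $O'_j$ together cover $K$. The class of their union is at most $2[U]$.
\end{proof}

The passage from a normal subgroup to the whole group uses the averaging idea of Naryshkin \cite{Nar-ext}, with Lemma \ref{balance} in place of towers.

\begin{prop}\label{comparison}
Assume that $\Gamma$ acts minimally on $X$, and that some normal subgroup $\Lambda$ acts through an abelian group with all orbits infinite. Then, for every nonempty open $U\subseteq X$, there is $\delta>0$ such that $[f]\le[U]$ whenever $f\in\C(X)^+$ satisfies $\mu(\supp f)<\delta$ for all $\mu\in\M(X,\Gamma)$.
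\end{prop}

\begin{proof}
Choose a nonempty open set $U_0$ with $3[U_0]\le[U]$, and a nonzero continuous $u:X\to[0,1]$ which vanishes off $U_0$. Choose $\delta>0$ with $\int u\,d\mu>3\delta$ for all $\mu\in\M(X,\Gamma)$.

Let $f$ be as stated, and put $K=\supp f$. There is a continuous $k:X\to[0,1]$ with $k=1$ on $K$ and $\int k\,d\mu<\delta$ for all $\mu$. Hence there are $h_1,\dots,h_J\in\Gamma$ with
\begin{equation}\label{gap}
\frac1J\sum_{i=1}^J(u-2k)(h_ix)>\delta,\qquad x\in X.
\end{equation}
Put $\eps=\delta/5J$, and take $\eta$ from Lemma \ref{balance} for the group $\Lambda$ and these $J$ and $\eps$. Choose a nonempty open set $W$ with
$$(2J+1)[W]\le[U_0]\qquad\text{and}\qquad\nu(\overline W)<\eta,\quad\nu\in\M(X,\Lambda).$$
Lemma \ref{pieces}, applied to $\Gamma$ and $W$, gives sets $P_j$ and $Z$ with $[Z]\le[W]$. Since $\Lambda$ is normal, $\Gamma$ preserves $\M(X,\Lambda)$, and so $\nu(\overline{P_j})<\eta$ for all $\nu\in\M(X,\Lambda)$.

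Let $\beta:X\to[0,1]$ be continuous, zero off $\bigcup_jP_j$, and equal to $1$ off $Z$. Apply Lemma \ref{balance} to $\beta k$ and to $\beta u$, obtaining sets $Q_i$ and $Q_i'$ respectively. Put
$$K_i=(K\setminus Z)\setminus\bigcup_{a\ne i}Q_a,\qquad U_i=Q_i'\cap U_0.$$
The $K_i$ are closed and cover $K\setminus Z$. The $U_i$ are disjoint open subsets of $U_0$. For $\nu\in\M(X,\Lambda)$,
$$\nu(K_i)<\frac1J\int k\,d\nu+2\eps,\qquad\nu(U_i)+\nu(Z)>\frac1J\int u\,d\nu-\eps.$$
Apply the $i$th pair of inequalities to the translate of $\nu$ by $h_i$, and sum over $i$. By \eqref{gap},
$$\sum_i\big(\nu(h_i^{-1}U_i)+\nu(h_i^{-1}Z)\big)-2\sum_i\nu(h_i^{-1}K_i)>\delta-5J\eps=0.$$
Lemma \ref{abelian}, with the list of closed sets padded by empty ones, now gives open sets $V_i\supseteq K_i$ with $\sum_i[V_i]\le2[U_0]+2J[Z]$. Therefore
\[ [f]\le[Z]+\sum_i[V_i]\le2[U_0]+(2J+1)[W]\le[U].\qedhere\]
\end{proof}

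\section{Commutative subalgebras which support $A$}\label{sec-support}

Throughout this section, $A$ is a simple, unital, infinite dimensional C*-algebra generated by a countable virtually solvable group $\Gamma$ of unitaries. Fix normal subgroups
$$\{1\}=\Gamma_0\le\Gamma_1\le\dots\le\Gamma_l$$
of $\Gamma$ such that each $\Gamma_{i+1}/\Gamma_i$ is abelian and $\Gamma/\Gamma_l$ is finite.

The subalgebra generated by $\Gamma_l$ has no finite dimensional representation. Indeed, otherwise one of its states has a finite dimensional GNS space, and then so does any extension of that state to $A$. Let $i$ be the largest index such that the subalgebra generated by $\Gamma_i$ has a finite dimensional representation, and put
$$N=\Gamma_i,\qquad M=\Gamma_{i+1},\qquad D=\overline{\mathrm{span}}\,N,\qquad B=\overline{\mathrm{span}}\,M.$$
Then $D$ is homogeneous (Lemma \ref{invariant}), $B$ has no finite dimensional representation, and $M/N$ is abelian. Let $Y$ be the spectrum of $\mathrm Z(D)$.

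The following lemma allows the terms of an invertible sum $\sum_jg_j^*qg_j$ to be realized inside a single copy of $q$.

\begin{lem}\label{extraction}
Let $C\subseteq A$ be a unital subalgebra, let $\phi$ be a pure state of $C$, and let $\mathcal S$ be the compact set of states of $A$ which extend $\phi$. Let $q\in A^+$ be nonzero. Suppose that there is a sequence $(v_n)$ in $A$ such that
\begin{enumerate}
\item $\psi(v_n^*v_n)=1$ for all $n$ and all $\psi\in\mathcal S$;
\item $\lim_n\sup_{\psi\in\mathcal S}\abs{\psi(v_m^*\gamma v_n)}=0$ for all $m$ and all $\gamma\in\Gamma$; and
\item for each $\gamma\in\Gamma$, the functions $\psi\mapsto\psi(v_n^*\gamma^*q\gamma v_n)$, $n\ge1$, form a relatively compact subset of $\C(\mathcal S)$.
\end{enumerate}
Then there is a nonzero $b\in C^+$ with $b\precsim q$.
\end{lem}

\begin{proof}
By Lemma \ref{invariant}, after scaling $q$ we may assume that $\sum_{j=1}^Jg_j^*qg_j\ge1$ for some $g_j\in\Gamma$. By (1) and density, (2) holds with any element of $A$ in place of $\gamma$. By (3), we may pass to a subsequence and assume that
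$$\abs{\psi(v_n^*g_j^*qg_jv_n)-\psi(v_1^*g_j^*qg_jv_1)}<\frac1{3J}$$
for all $n$, all $j$, and all $\psi\in\mathcal S$. By (2), choose $n_1<\dots<n_J$ such that $\abs{\psi(v_{n_j}^*g_j^*qg_kv_{n_k})}<1/3J^2$ for $j\ne k$ and $\psi\in\mathcal S$. Put $z=\sum_jg_jv_{n_j}$. Then $\psi(z^*qz)\ge1/3$ for all $\psi\in\mathcal S$.

Since $C$ is separable and $\phi$ is pure, there is a positive contraction $e\in C$ such that $\phi$ is the only state of $C$ taking the value $1$ at $e$. Every state of $A$ is then strictly positive on $z^*qz+1-e$. So $e-1+c\le z^*qz$ for some $c>0$, and $b=(e-1+c)_+$ is nonzero and satisfies $b\precsim z^*qz\precsim q$.
\end{proof}

\begin{lem}\label{B-supports}
The subalgebra $B$ supports $A$.
\end{lem}

\begin{proof}
Let $\phi$ be a pure state of $B$, with GNS triple $(\pi,H,\xi)$. As $H$ is infinite dimensional, Kadison's transitivity theorem gives $v_n\in B$ such that the vectors $\xi_n=\pi(v_n)\xi$ are orthonormal.

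Let $\psi$ extend $\phi$, and let $V_\psi:H\to H_\psi$ be the canonical isometry of GNS spaces. For $\gamma\in\Gamma$, the contraction $V_\psi^*\pi_\psi(\gamma)V_\psi$ intertwines the irreducible representations $\pi$ and $\pi\circ\mathrm{Ad}\,\gamma$. By Schur's lemma it equals $t_\gamma(\psi)T_\gamma$, where the operator $T_\gamma$ does not depend on $\psi$, and $t_\gamma\in\C(\mathcal S)$. Hence
$$\psi(v_m^*\gamma v_n)=t_\gamma(\psi)\langle T_\gamma\xi_n,\xi_m\rangle.$$
This gives condition (2) of Lemma \ref{extraction}. It also shows that the functions $\psi\mapsto\psi(v_n^*av_n)$ form a relatively compact set when $a\in\Gamma$. The elements $a$ with this property form a closed subspace, so every $a\in A$ has it. Thus Lemma \ref{extraction} applies to every $q$.
\end{proof}

\begin{lem}\label{case-infinite}
If $M$ has an infinite orbit in $Y$, then $\C(Y)$ supports $A$.
\end{lem}

\begin{proof}
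By Lemma \ref{B-supports} it is enough to consider a nonzero $q\in B^+$. Choose $y\in Y$ and $v_n\in M$ such that the points $v_ny$ are distinct. We apply Lemma \ref{extraction} with $C=\C(Y)$ and with $\phi$ the evaluation at $y$.

For $\psi\in\mathcal S$, the algebra $\C(Y)$ lies in the multiplicative domain of $\psi$, so $\psi(\gamma)=0$ unless $\gamma y=y$. Hence $\psi(v_m^*\gamma v_n)=0$ unless $\gamma v_ny=v_my$, which gives (2).

Let $u\in M$. Since $M/N$ is abelian, $v_n^*uv_n=d_nu$ with $d_n\in N$. For $d\in D$, the function $\psi\mapsto\psi(du)$ depends only on the image of $d$ in the finite dimensional algebra $D_y$. So the functions $\psi\mapsto\psi(v_n^*uv_n)$ form a bounded subset of a finite dimensional space. By density, relative compactness holds for every element of $B$ in place of $u$, and in particular for $\gamma^*q\gamma$. This gives (3).
\end{proof}

For the remaining case we need a fact about twisted abelian groups.

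\begin{lem}\label{twisted}
Let $L$ be a countable abelian group. Let $T$ be a unital C*-algebra densely spanned by unitaries $w_\lambda$, $\lambda\in L$, with $w_\lambda w_\kappa\in\mathbb Tw_{\lambda+\kappa}$. If $T$ has no finite dimensional representation, then it is $\ZZ$-stable. If, in addition, its centre is trivial, then it is simple and has a unique tracial state.
\end{lem}

\begin{proof}
Define a bicharacter $\omega$ by $w_\lambda w_\kappa=\omega(\lambda,\kappa)w_\kappa w_\lambda$, and let $R=\{\lambda:\omega(\lambda,\cdot)=1\}$. The $w_\lambda$ with $\lambda\in R$ are central, so $R$ has infinite index.

For a finite set $F\subseteq L$ and $\eps>0$, let $L'=\{\lambda:\abs{\omega(\lambda,\kappa)-1}<\eps\text{ for all }\kappa\in F\}$. Finitely many translates of $L'$ cover $L$, so $\mathfrak m(L')>0$ for an invariant mean $\mathfrak m$. Suppose that $\operatorname{Re}\omega\ge1/2$ on $L'\times L'$. Then each character $\chi=\omega(\lambda,\cdot)$, $\lambda\in L'$, satisfies $\abs{\mathfrak m(1_{L'}\chi)}\ge\mathfrak m(L')/2$. Distinct characters are orthonormal for $\mathfrak m$, so by Bessel's inequality there are only finitely many such $\chi$. Then $L'$, and hence $L$, lies in finitely many cosets of $R$, which is a contradiction.

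It follows that the central sequence algebra of $T$ contains unitaries $u,v$ with $uv=\zeta vu$ for a scalar $\zeta\ne1$. A rotation algebra with $\zeta\ne1$ is either homogeneous of degree at least two, or contains $\mathrm M_2\oplus\mathrm M_3$ unitally \cite{BKR}. So $T$ is $\ZZ$-stable by Theorem \ref{Z-facts}(1).

The last assertion is classical \cite{Slawny}. The automorphisms $\mathrm{Ad}\,w_\kappa$ generate a compact group, and averaging over it is a faithful conditional expectation onto the centre which preserves every closed ideal and every trace.
\end{proof}

\begin{lem}\label{fibres}
Assume that all $M$-orbits in $Y$ are finite, and let $X$ be the spectrum of $\mathrm Z(B)$. Then each fibre $B_x$, $x\in X$, is a matrix algebra over an algebra $T$ as in Lemma \ref{twisted}. In particular, it is $\ZZ$-stable.
\end{lem}

\begin{proof}
The $M$-invariant functions on $Y$ are central in $B$, so they become scalars in $B_x$. By Lemma \ref{finite-orbits}, the image of $\C(Y)$ in $B_x$ is the algebra of functions on a single orbit $My$. So the image $D'$ of $D$ is a finite direct sum of matrix algebras, permuted transitively by $M$. Let $e$ be a minimal projection in the summand at $y$. All minimal projections of $D'$ are equivalent in $B_x$, and therefore $B_x$ is a matrix algebra over $T=eB_xe$.

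For $u\in M$, the space $eD'ue=eD'(ueu^*)u$ depends only on the coset $Nu$. It is zero if $uy\ne y$, and it is spanned by a unitary of $T$ if $uy=y$. These spaces span a dense subspace of $T$, and $(eD'ue)(eD'u'e)\subseteq eD'uu'e$. So $T$ has the required form, with $L=\{u\in M:uy=y\}/N$. It has no finite dimensional representation because $B$ has none.
\end{proof}

\begin{lem}\label{case-finite}
Assume that all $M$-orbits in $Y$ are finite, and let $X$ be the spectrum of $\mathrm Z(B)$. If $X$ is finite, then $A$ is $\ZZ$-stable. If $X$ is infinite, then $\C(X)$ supports $A$.
\end{lem}

\begin{proof}
Let $X$ be finite. Then $B=\bigoplus_xB_x$, and each $B_x$ has trivial centre. By Lemmas \ref{twisted} and \ref{fibres}, $B_x$ is simple and $\ZZ$-stable, and has a unique tracial state. It is nuclear since $M$ is amenable. As $\Gamma$ is transitive on $X$, the crossed product $B\rtimes\Gamma$ is a matrix algebra over the crossed product of $B_x$ by the stabilizer of $x$. So it is $\ZZ$-stable by Theorem \ref{Z-facts}(3), and so is its quotient $A$.

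Let $X$ be infinite, and let $q\in B^+$ be nonzero. Choose $g_1,\dots,g_J\in\Gamma$ with $\sum_jg_j^*qg_j$ invertible. Fix $x\in X$. Its orbit is infinite, so there are $v_1,\dots,v_{J+2}\in\Gamma$ such that the finite sets $\{g_jv_nx:1\le j\le J\}$, $1\le n\le J+2$, are mutually disjoint. Let $S$ be their union. Write $\gamma_{n,j}=g_jv_n$ and $y_{n,j}=\gamma_{n,j}x$. Each point of $S$ equals $y_{n,j}$ for at most $J$ pairs $(n,j)$.

By Theorem \ref{Z-facts}(2), for each $y\in S$ there is $b^{y}\in B^+$ such that
\begin{equation}\label{divide}
J[(b^y)_y]\le[q_y]\le(J+1)[(b^y)_y]\qquad\text{in }B_y.
\end{equation}
Conjugation by $\gamma_{n,j}^*$ maps $B_{y_{n,j}}$ isomorphically onto $B_x$. Put $a_{n,j}=\gamma_{n,j}^*b^{y_{n,j}}\gamma_{n,j}$. For each $n$, the sum $\sum_j\gamma_{n,j}^*q\gamma_{n,j}$ is invertible, so \eqref{divide} gives $[1]\le(J+1)\sum_j[(a_{n,j})_x]$ in $B_x$. Sum over $n$ and apply Theorem \ref{Z-facts}(2). This gives $[1]\le\sum_{n,j}[(a_{n,j})_x]$, and hence, for some $\eps>0$,
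\begin{equation}\label{unit}
[1]\le\sum_{n,j}\big[((a_{n,j}-\eps)_+)_x\big]\qquad\text{in }B_x.
\end{equation}

Such relations spread to neighbourhoods. Indeed, let $a,b$ be positive matrices over $B$ with $a_y\precsim b_y$, and let $\eps>0$. By upper semicontinuity of the norm, there is $d$ with $(a-\eps)_+=d^*bd$ over a closed neighbourhood of $y$. So $f(a-\eps)_+\precsim fb$ for all $f\in\C(X)^+$ supported near $y$.

By \eqref{divide}, there are therefore $f_y\in\C(X)^+$, $y\in S$, with disjoint supports, such that $f_y(y)>0$ and $J[f_y(b^y-\eps)_+]\le[f_yq]$. Let $f\in\C(X)^+$ be nonzero and supported sufficiently close to $x$. Then $f_{y_{n,j}}$ is strictly positive on $\gamma_{n,j}\supp f$, and, by \eqref{unit}, one has in $A$
$$[f]\le\sum_{n,j}[f(a_{n,j}-\eps)_+]\le\sum_{y\in S}J[f_y(b^y-\eps)_+]\le\sum_{y\in S}[f_yq]\le[q].$$
Together with Lemma \ref{B-supports}, this shows that $\C(X)$ supports $A$.
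\end{proof}

\begin{prop}\label{dichotomy}
Either $A$ is $\ZZ$-stable, or there is an invariant unital subalgebra $\C(X)\subseteq A$ such that
\begin{enumerate}
\item $\C(X)$ supports $A$,
\item $\Gamma$ acts minimally on $X$, and
\item some normal subgroup of $\Gamma$ acts on $X$ through an abelian group, with all orbits infinite.
\end{enumerate}
\end{prop}

\begin{proof}
Assume that $A$ is not $\ZZ$-stable. By Lemmas \ref{invariant}, \ref{case-infinite} and \ref{case-finite}, there is an invariant subalgebra $\C(X')$ which satisfies (1) and (2), with $X'$ infinite. Let $k$ be the largest index such that $\Gamma_k$ has a finite orbit in $X'$. Then $k<l$. By Lemma \ref{finite-orbits}, the $\Gamma_k$-invariant functions form an invariant subalgebra $\C(X)$, with $X=X'/\Gamma_k$. It satisfies (2), and it satisfies (3) with the subgroup $\Gamma_{k+1}$.

Let $U\subseteq X'$ be open and nonempty, and let $\{x_1,\dots,x_r\}$ be a $\Gamma_k$-orbit. Choose $\gamma_i\in\Gamma$ such that the points $\gamma_ix_i$ are distinct and lie in $U$. Any $f\in\C(X)^+$ supported close enough to this orbit is a sum of $r$ functions which the $\gamma_i$ move to disjoint subsets of $U$. So $[f]\le[U]$, and (1) holds.
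\end{proof}

\section{Zero divisors and limits of invertible elements}\label{sec-zero}

Note that $\GL$ is closed under products and contains every self-adjoint element.

\begin{lem}\label{absorb}
Let $A$ be a unital C*-algebra, and let $h,f\in A^+$ satisfy $hf=f$. Let $y,z\in A$ satisfy
$$hy=yh=hz=zh=0,\qquad y^*y\precsim f,\qquad 1+z\in\GL.$$
Then $(1-h)^2+z+y\in\GL$.
\end{lem}

\begin{proof}
Let $\eps>0$. Choose $\beta$ with $\beta^*\beta=f_\eps(y^*y)$ and $\beta\beta^*\in\overline{fAf}$, and put $\alpha=y\beta^*$. Then
$$h\beta=\beta,\qquad\beta h=0,\qquad\alpha h=\alpha,\qquad h\alpha=0.$$
Hence $\alpha^2=\beta^2=\alpha z=z\beta=0$. So $1+\alpha$ and $1+\beta$ are invertible, and
$$(1-h)(1+\alpha)(1+z)(1+\beta)(1-h)=(1-h)^2+z+yf_\eps(y^*y).$$
The left side lies in $\GL$. Let $\eps\to0$.
\end{proof}

The next lemma plays the role of Proposition 6.2 of \cite{LN}. It does not need freeness or a conditional expectation.

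\begin{lem}\label{hole}
Let $A$ be a simple unital C*-algebra generated by an amenable group $\Gamma$ of unitaries. Let $\C(X)$ be an infinite dimensional invariant unital subalgebra which supports $A$. Let $a\in A$ be non-invertible, and let $\eps>0$. Then there are unitaries $w_1,w_2\in A$, a finite sum $a'=\sum_\gamma f_\gamma\gamma$ with $f_\gamma\in\C(X)$, and a nonempty open set $E\subseteq X$ such that $\norm{w_1aw_2-a'}<\eps$, and $\psi a'=a'\psi=0$ for all $\psi\in\C(X)$ supported in $E$.
\end{lem}

\begin{proof}
Since $A$ is finite, by \cite[Proposition 3.2]{Ror-UHF} we may assume that $b_1a=ab_2=0$ for some nonzero $b_1,b_2\in A^+$. We may also assume that $\norm a\le1$. Let $\eta>0$.

As $\C(X)$ supports $A$, there is a contraction $r$ with $rr^*\in\overline{b_2Ab_2}$ such that $r^*r$ lies in $\C(X)$ and equals $1$ near some point $x$. Thus $ar=0$. Approximate $r$ to within $\eta$ by a linear combination of a finite set $S\subseteq\Gamma$. Choose $\gamma\in\Gamma$ with $\gamma x\notin Sx$, and a neighbourhood $U$ of $x$ such that $r^*r=1$ on $U$ and $\gamma U\cap SU=\emptyset$. Let $\varphi:X\to[0,1]$ be supported in $\gamma U$ and equal to $1$ on a nonempty open set $E_2$. The element $v=r\gamma^*\varphi$ satisfies
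$$av=0,\qquad v^*v=\varphi^2,\qquad\norm{\varphi v}<\eta.$$
Let $\psi:X\to[0,1]$ be continuous and supported in $E_2$. Then $v^*v\psi=\psi$, $\norm{v^*\psi}<\eta$ and $\norm{v^2}<\eta$. So the path $z(t)=\psi\cos t+v\psi\sin t$ satisfies
$$\norm{z'(t)-(v-v^*)z(t)}\le2\eta.$$
Hence the unitary $w_2=\exp(\frac\pi2(v-v^*))$ satisfies $\norm{w_2\psi-v\psi}\le\pi\eta$, and so $\norm{aw_2\psi}\le\pi\eta$.

In the same way, there are a unitary $w_1$ and a nonempty open set $E_1$ with $\norm{\psi w_1a}\le\pi\eta$ for all continuous $\psi:X\to[0,1]$ supported in $E_1$. Multiplying $w_2$ on the right by an element of $\Gamma$ translates $E_2$. So, by minimality, we may assume that $E_1\cap E_2\ne\emptyset$. Take $\psi$ supported in $E_1\cap E_2$ and equal to $1$ on a nonempty open set $E$. Put $a'=(1-\psi)a''(1-\psi)$, where $a''\in\mathrm{span}\,\Gamma$ is within $\eta$ of $w_1aw_2$. Then $\norm{w_1aw_2-a'}\le(2\pi+1)\eta$.
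\end{proof}

\begin{prop}\label{criterion}
Let $A$ be a simple unital C*-algebra generated by a countable amenable group $\Gamma$ of unitaries. Assume that there is an invariant unital subalgebra $\C(X)$ with properties \textup{(1)--(3)} of Proposition \ref{dichotomy}. Then $\mathrm{tsr}(A)=1$.
\end{prop}

\begin{proof}
By Lemma \ref{hole}, it is enough to show that $a\in\GL$ whenever $a=\sum_{\gamma\in F}f_\gamma\gamma$ is annihilated on both sides by all functions supported in a nonempty open set $E$. Here $F$ is finite, and we may assume that $1\in F$.

Choose continuous functions $\chi,\chi':X\to[0,1]$ supported in $E$, such that $\chi'\chi=\chi$ and $\chi=1$ on a nonempty open set $E'$. Choose $h_1,h_2:X\to[0,1]$ with disjoint supports in $E'$, such that $h_i=1$ on a nonempty open set $U_i$. Put $x=a-1+\chi$. Then $h_ix=xh_i=0$ for $i=1,2$.

By Propositions \ref{blocks} and \ref{comparison}, there are $\theta_1,\dots,\theta_m$ as in Proposition \ref{blocks}, for the set $F$, such that
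$$[\theta_j]\le[U_1],\quad 1\le j\le m,\qquad\text{and}\qquad2[1-\theta]\le[U_2].$$
Put $x_j=\theta_jx\theta_j$ and $y=x-\theta x\theta$. All of these elements are annihilated on both sides by $h_1$ and $h_2$. Since $\theta_j\gamma\theta_k=0$ for $\gamma\in F$ and $j\ne k$,
$$\theta x\theta=\sum_jx_j,\qquad\text{and}\qquad x_jx_k=0\quad(j\ne k).$$

One has $[x_j^*x_j]\le[\theta_j]\le[U_1]$. So Lemma \ref{absorb}, with $h=h_1$ and $z=0$, gives $(1-h_1)^2+x_j\in\GL$ for each $j$. Therefore
$$1+z:=\prod_{j=1}^m\big((1-h_1)^2+x_j\big)=(1-h_1)^{2m}+\theta x\theta\in\GL,$$
and $h_2z=zh_2=0$.

Since $y=(1-\theta)x+\theta x(1-\theta)$, one has $[y^*y]\le2[1-\theta]\le[U_2]$. By Lemma \ref{absorb} again, now with $h=h_2$,
$$(1-h_2)^2+z+y=a+g\in\GL,\qquad\text{where}\quad g=(1-h_1)^{2m}+(1-h_2)^2-2+\chi.$$
The function $g$ vanishes wherever $\chi$ does, so $\chi'g=g$. Hence $a=(1-\chi')(a+g)\in\GL$.
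\end{proof}

\section{Stable rank of simple quotients}

\begin{thm}\label{main}
Let $A$ be a simple unital C*-algebra which is generated by a virtually solvable subgroup $\Gamma$ of its unitary group. Then $\mathrm{tsr}(A)=1$.
\end{thm}

\begin{proof}
Suppose first that $\Gamma$ is countable. If $A$ is finite dimensional, there is nothing to prove. If $A$ is $\ZZ$-stable, use Theorem \ref{Z-facts}(2), recalling that $A$ is finite. Otherwise, use Propositions \ref{dichotomy} and \ref{criterion}.

In general, any $a\in A$ lies in the subalgebra $A_1$ generated by a countable subgroup $G_1\le\Gamma$. Given a countable subgroup $G_n$ generating $A_n$, choose a countable dense set of positive elements $q$ of norm one in $A_n$. By Lemma \ref{invariant}(1), there is a countable subgroup $G_{n+1}\supseteq G_n$ such that each $(q-1/2)_+$ is full in the subalgebra $A_{n+1}$ which $G_{n+1}$ generates. Then $\bigcup_nG_n$ generates a simple subalgebra which contains $a$. By the countable case, $a\in\GL$.
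\end{proof}

\begin{cor}\label{cor-group}
Let $G$ be a virtually solvable discrete group, and let $\sigma$ be a $\mathbb T$-valued $2$-cocycle on $G$. Then every simple quotient of $\C^*(G,\sigma)$ has stable rank one. In particular, $\C^*(G,\sigma)$ has stable rank one whenever it is simple.
\end{cor}

\begin{proof}
The scalars of modulus one and the canonical unitaries generate a central extension of $G$, which is again virtually solvable.
\end{proof}

\begin{cor}\label{cor-linear}
Let $G$ be an amenable linear group which is finitely generated, or is defined over a field of characteristic zero. Then every simple quotient of $\C^*(G,\sigma)$ has stable rank one.
\end{cor}

\begin{proof}
By the Tits alternative, $G$ is virtually solvable.
\end{proof}

\begin{cor}\label{cor-crossed}
Let a virtually solvable discrete group $G$ act on a compact Hausdorff space $X$, and let $\sigma$ be a $2$-cocycle with values in $\C(X,\mathbb T)$. Then every simple quotient of $\C(X)\rtimes_\sigma G$ has stable rank one.
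\end{cor}

\begin{proof}
The twisted crossed product is generated by an extension of $G$ by the abelian group $\C(X,\mathbb T)$.
\end{proof}

\begin{cor}\label{cor-canc}
Let $A$ be as in Theorem \ref{main}. Then
\begin{enumerate}
\item $A$ has cancellation of projections, and $\mathrm U(A)/\mathrm U_0(A)\cong\mathrm K_1(A)$;
\item the Cuntz semigroup of $A$ is weakly cancellative;
\item the real rank of $A$ is at most one; and
\item if $A$ is separable and infinite dimensional, then every strictly positive lower semicontinuous affine function on the tracial simplex is the rank function of a positive element of $A\otimes\mathcal K$.
\end{enumerate}
\end{cor}

\begin{proof}
These follow from stable rank one, by \cite{Rieffel,Rieffel2}, \cite[Theorem 4.3]{RW}, \cite{BP} and \cite[Theorem 8.11]{Thiel}, respectively. For (4), note that $A$ is nuclear, so that its quasitraces are traces.
\end{proof}

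\section{A remark on amenable groups}\label{sec-remark}

Sections \ref{sec-part}, \ref{sec-comp} and \ref{sec-zero} are valid for every countable amenable group. Solvability is used only in Section \ref{sec-support}, to produce a subalgebra to which they apply. Lemma \ref{B-supports}, for instance, holds for any invariant subalgebra which has an infinite dimensional irreducible representation. It is the step from $B$ down to a commutative subalgebra which needs the abelian quotient $M/N$.

Some restriction of this kind cannot be avoided by the present method. A simple C*-algebra generated by an amenable group need not come with any evident invariant commutative subalgebra. We do not know whether every such algebra has stable rank one, even when the group is locally virtually abelian.

\end{document}
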